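\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\V}{\mathfrak{V}}
\newcommand{\E}{\textup{(E)}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Hom}{\operatorname{Hom}}
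\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[0-cycles on fibrations with simply connected fibres]{Local-global principle for 0-cycles on fibrations with simply connected fibres over arbitrary bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\to B$ be a fibration over a number field, and assume that the local-to-global sequence $\E$ for 0-cycles is exact for $B$ and for most closed fibres. We study its exactness for $X$, with no geometric hypothesis on $B$. The geometric generic fibre is only required to have no abelian \'etale covers, so it may be a K3 surface or of general type. The sequence is exact if the generic fibre has a 0-cycle of degree $1$, or if $X$ is a product. If the fibres in codimension $1$ merely have a component of multiplicity $1$, it is exact up to an explicit finite group, which we show to vanish in several situations.
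\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $X$ be a smooth projective variety over a number field $k$. A conjecture of Colliot-Th\'el\`ene, Sansuc, Kato and Saito predicts the exactness of
$$\varprojlim_n\CH_0(X)/n\to\prod_{v}\varprojlim_n\CH'_0(X_{k_v})/n\to\Hom(\Br X,\Q/\Z).\leqno\E$$
The fibration method seeks to deduce this from the same property for the base and the fibres of a morphism $X\to B$. The closest earlier results are the following.
\begin{itemize}
\item[-] Harpaz and Wittenberg \cite{HW} allow arbitrary degenerate fibres. Their base is a curve $C$, a projective space, or $C\times\P^m$. Their generic fibre is rationally connected, or at least has trivial $H^1$ and geometrically trivial $\CH_0$.
\item[-] Liang \cite{L} allows other bases, for fibrations which are split in codimension $1$ or have a generic 0-cycle of degree $1$. His base has $H^1(\cO)=H^2(\cO)=0$ and torsion-free N\'eron--Severi group, and in the second case so does his generic fibre. The \emph{rational points} of $B$ must be dense in the Brauer--Manin set over finite extensions of $k$. He asks whether $\E$ for $B$ would be enough \cite[Rem.~2.9]{L}.
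\item[-] Varieties with $H^2(\cO)\neq0$ occur in Liang's theorem on products \cite{Lprod}, under finiteness assumptions on Brauer groups. They also occur as fibres in Ieronymou's work \cite{Ie}, under forms of the Tate and Mumford--Tate conjectures.
\end{itemize}

\subsection{Our results}
We remove the geometric conditions on the base, and the condition on $H^2(\cO)$ of the fibres. No form of the Tate conjecture is assumed. The terminology is explained in \S\ref{notation}, and more detailed statements are given in \S\ref{statements}.

\begin{thm}[\textit{cf.} Theorems \ref{main} and \ref{index}, and \S\ref{appl}]\label{intro}
Let $f:X\to B$ be a fibration over $k$ with $\dim B\geq2$. Suppose that $H^1(X_{\bar\eta},\Q/\Z)=0$, and that $\E$ is exact for $B$ and for the smooth closed fibres of $f$.
\begin{enumerate}
\item If the generic fibre has a 0-cycle of degree $1$, or if $f$ is a projection $B\times V\to B$, then $\E$ is exact for $X$.
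\item If each fibre in codimension $1$ has a component of multiplicity $1$, then the homology of $\E$ for $X$ is finite. It is a subquotient of the dual of the group $\Delta(f)$ of Definition \ref{defect}.
\item In the situation of \textup{(2)}, suppose that $B$ is geometrically rationally connected, and that Galois acts on $H^2(B_{\bar k},\Q/\Z(1))$ through a group with cyclic Sylow subgroups. Then $\E$ is exact for $X$.
\end{enumerate}
\end{thm}

Together with Theorem \ref{split} on split fibrations, this answers Liang's question affirmatively. The Galois condition in (3) holds over every number field containing a certain finite extension of $k$ which depends only on $B$.

The introduction of \cite{L} identifies the main obstacle as that of approximating local 0-cycles on $B$ by a single closed point. Proposition \ref{closed} achieves this on any variety satisfying $\E$.

The statement one would most like is (2) with the conclusion that $\E$ is exact. We do not prove this in general. Remark \ref{open} explains what it would entail.

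\section{Main results and applications}

\subsection{Notation and terminology}\label{notation}
A variety is \emph{nice} if it is smooth, projective and geometrically integral. A \emph{fibration} is a dominant morphism $f:X\to B$ of nice varieties with integral geometric generic fibre $X_{\bar\eta}$. We write $X_Z=X\times_BZ$ and $X_v=X\otimes_kk_v$. The letter $S$ denotes a finite set of places of $k$, and $\F_v$ is the residue field at $v$.

An open subset of $B$ is \emph{big} if its complement has codimension $\geq2$. A \emph{Hilbertian subset} is the set of closed points of a dense open subset $U$ over which finitely many given connected finite \'etale covers of $U$ have connected fibres.

The group $\CH'_0(X_v)$ is $\CH_0(X_v)$ if $v$ is finite, and its quotient by the norms from $\bar k_v$ otherwise. Let $\A(X)$ be the middle term of $\E$. Let $\G(X)\subset\A(X)^{\Br}$ be the image of the first map and the kernel of the second. We give $\A(X)$ the topology defined by its discrete quotients $\prod_{v\in S}\CH'_0(X_v)/n$. The local pairing of a Brauer class $A$ with a 0-cycle $z$ is written $\langle A,z\rangle\in\Q/\Z$.

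Cohomology is \'etale. The sheaf $\mu$ is either $\Q/\Z(1)$ or its $n$-primary part $\mu_{n^\infty}$, and $H^i(Y)$ means $H^i(Y,\mu)$. Classes of $H^2(Y)$ pair with 0-cycles through $\Br Y$. A morphism $Y\to Z$ has relative cohomology groups, which fit into an exact sequence
$$H^2(Z)\to H^2(Y)\to H^3(Z,Y)\xrightarrow{\ \partial\ }H^3(Z)\to H^3(Y).$$

\begin{defn}\label{defect}
A class $\beta\in H^3(B,\Q/\Z(1))$ extends to a smooth projective model $\cB$ over some ring $\cO_S$ of $S$-integers. Let $\V(B)$ be the group of those $\beta$ which, for almost all $v$, vanish on every smooth projective $\F_v$-curve mapping to $\cB_{\F_v}$.

Let $\Delta(f)\subset\V(B)$ consist of the classes that vanish on $f^{-1}(B^0)$ for some big open subset $B^0$.
\end{defn}

\subsection{Statements of the main results}\label{statements}
In the three theorems, $f:X\to B$ is a fibration over $k$ with $\dim B\geq2$.

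\begin{thm}\label{main}
Suppose that
\begin{enumerate}
\item[1.1,] $H^1(X_{\bar\eta},\Q/\Z)=0$;
\item[1.2,] the fibre over each codimension $1$ point of $B$ has a component of multiplicity $1$;
\item[2,] $\E$ is exact for $X_b$ over $k(b)$, for all $b$ in a Hilbertian subset of $B$;
\item[3,] $\E$ is exact for $B$.
\end{enumerate}
Then $\Delta(f)$ is finite and is killed by the index of the generic fibre. The homology $\A(X)^{\Br}/\G(X)$ is a subquotient of $\Hom(\Delta(f),\Q/\Z)$. In particular $\E$ is exact for $X$ if $\Delta(f)=0$.
\end{thm}

\begin{thm}\label{index}
Suppose that hypotheses \textup{1.1, 2} and \textup{3} hold, and that the generic fibre has a 0-cycle of degree $1$. Then $\E$ is exact for $X$.
\end{thm}

\begin{thm}\label{split}
Suppose that $\E$ is exact for $B$. Suppose that there is a finite set of places $S_0$ such that, for all $b$ in a Hilbertian subset of $B$,
\begin{enumerate}
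\item[1,] $X_b$ has a local 0-cycle of degree $1$ at each place of $k(b)$ not above $S_0$;
\item[2,] $X_b$ satisfies weak approximation for 0-cycles of degree $1$.
\end{enumerate}
Then $\E$ is exact for $X$.
\end{thm}

Weak approximation has the same meaning as in \cite{L}: every family of local 0-cycles of degree $1$ agrees with a global one modulo any given $n$, at any given finite set of places.

\subsection{Several remarks on the theorems}

\begin{rem}
For rationally connected $B$, the hypothesis of \cite{L} on rational points implies $\E$ for $B$, by \cite{L13}. Splitness in codimension $1$ implies hypothesis 1 of Theorem \ref{split}, by \cite[Rem.~2.12]{L}. So Theorems \ref{split} and \ref{index} contain Theorems 1.1 and 1.2 of \cite{L} when $\dim B\ge2$. The hypothesis on $\CH_0(X)$, used there to pass from approximation to exactness, is not needed (Lemma \ref{exact}).
\end{rem}

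\begin{rem}
Hypotheses 1.1 and 1.2 hold if $X_{\bar\eta}$ is rationally connected, the second by \cite{GHS}. They also hold for families of K3 surfaces, or of complete intersections of dimension $\geq2$ and any degree, whose fibres in codimension $1$ are reduced. We do not need $\Br X_b/\Br k(b)$ to be finite.
\end{rem}

\begin{rem}\label{open}
Let $B$ be geometrically rational, with a rational point and with N\'eron--Severi torus $T$. Twist the universal torsor through this point by an everywhere locally trivial class of $H^1(k,T)$, and let $X\to B$ be a smooth compactification. Then $X$ has points everywhere locally and has constant Brauer group \cite{CTSa}. The fibres are birational to torsors under tori, so they satisfy $\E$. Removing $\Delta(f)$ from Theorem \ref{main} would therefore produce a 0-cycle of degree $1$ on each such twist, from $\E$ for $B$ alone. We do not know how to do this for a general $B$.
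\end{rem}

\subsection{Applications}\label{appl}
Assume 1.1 and 1.2. We list cases in which $\Delta(f)=0$. Here $\mu=\Q/\Z(1)$, and $X^0\to B^0$ is as in Lemma \ref{bigopen}.

\smallskip
\noindent$(B_1)$ \emph{The base is geometrically rationally connected, and the image $G$ of Galois in $\operatorname{Aut}H^2(B_{\bar k})$ has cyclic Sylow subgroups.}

The group $G$ is finite, because $H^2(B_{\bar k})$ is an extension of a finite group by $\Pic B_{\bar k}\otimes\Q/\Z$. Put $d=\dim B$. For almost all $v$ the reduction of $B$ is separably rationally connected. A recent preprint of Tian and Xu \cite[Thm.~1.3]{TX}, applied to $\cB_{\F_v}\times\P^1$, shows that
$$\CH_1(\cB_{\F_v})\otimes\Z_\ell\to H^{2d-2}(\cB_{\F_v},\Z_\ell(d-1))$$
is then surjective for $v\nmid\ell$. This is our only use of \cite{TX}.

By Poincar\'e duality, a class $\beta\in\V(B)$ vanishes on $\cB_{\F_v}$ for almost all $v$. By proper base change it vanishes on $B_v$. Since $H^1(B_{\bar k})=0$ and $H^3(k)=0$, it is determined by a class of $H^1(k,H^2(B_{\bar k}))$ which is trivial at almost all places. By Chebotarev's theorem this class comes from $G$ and vanishes on all cyclic subgroups. So it is zero.

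\smallskip
\noindent$(B_2)$ \emph{The base is a surface with $p_g=0$ and $H^1(B_{\bar k})=0$, and $G$ has cyclic Sylow subgroups.}

The same argument applies. The surjectivity now follows from the Kummer sequence, as the $\ell$-primary Brauer group of $\cB_{\F_v}$ is finite.

\smallskip
\noindent$(F_1)$ \emph{The base is arbitrary and $X=B\times V$.}

The group $H^3(B^0,X^0)$ consists of the Galois invariants of $H^2(V_{\bar k})$. These come from $H^2(V)$, since $H^1(V_{\bar k})=0$ and $H^3(k)=0$. Hence $\partial=0$.

\smallskip
\noindent$(F_2)$ \emph{The base is arbitrary, the fibres in codimension $1$ are geometrically integral, and the Galois invariants of $H^2(X_{\bar\eta})$ come from $\Pic X\otimes\Q/\Z$.}

Let $R$ be a strict local ring of $B$ of dimension $1$. The special fibre of $X_R$ is an integral principal divisor, and the fraction field of $R$ has cohomological dimension $1$. So $H^2(X_R)$ injects into $H^2(X_{\bar\eta})$. Thus $H^3(B^0,X^0)$ injects into the Galois invariants, and again $\partial=0$.

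\smallskip
For unconditional examples, recall that $\E$ is exact for smooth compactifications of all homogeneous spaces of connected linear groups \cite{HW20}. It is also exact for fibrations into such spaces over $\P^m$ \cite{HW}. All of these may serve as bases and as fibres, although their rational points are not understood in general.

\section{Proofs of the theorems}

\subsection{Preliminaries for the proofs}
We use the following facts without further comment.
\begin{itemize}
\item[-] A 0-cycle on a smooth variety can be moved into any dense open subset.
\item[-] Over a local field, the class of a point in $\CH_0/n$ is locally constant \cite[Lem.~1.8]{W}, and so is the value of a Brauer class.
\item[-] On a smooth $k$-rational variety, the rational points of a Hilbertian subset satisfy weak approximation \cite{Ek}.
\item[-] $H^3(R,\mu)=0$ if $R$ is a local field, a number field, or a ring of $S$-integers in which the primes of $\mu$ are invertible \cite[I.4.10, II.2.9]{Mi}. The same holds for the function field of a nice curve $C$ over $k$. Indeed $H^3(k(C),\mathbb G_m)=H^3(k,\bar k(C)^*)$ is detected at the real places, where it vanishes by periodicity and Hilbert's Theorem 90.
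\end{itemize}

\begin{lem}\label{exact}
Let $X$ be nice. If $e\A(X)^{\Br}$ lies in the closure of $\G(X)$ for some $e\geq1$, then $\G(X)$ is closed.
\end{lem}

\begin{proof}
We first show that $\ell^r\A(X)^{\Br}$ is open in $\A(X)^{\Br}$ for each prime power $\ell^r$. We may work with $\ell$-adic components.

Let $\cX$ be a smooth projective model over $\cO_S$, where $S$ contains the places above $\ell$ and $\infty$. For $v\notin S$, the $\ell$-adic completion $M_v$ of $\CH_0(X_v)$ is the dual of $H^1(\cX_{\F_v},\Q_\ell/\Z_\ell)$, by \cite[Cor.~0.10]{SS} and \cite{KS}. Brauer classes pair with it through their residues. For $v\in S$, let $M_v$ be the image of the completed Chow group in the finitely generated $\Z_\ell$-module $\Hom(\Br X_v\{\ell\},\Q/\Z)$. Let $\ell^a$ kill the torsion of $M_v$ for all $v\in S$.

Let $M\subset\prod_vM_v$ be the orthogonal of $\Br X\{\ell\}$. It is a compact quotient of $\A(X)^{\Br}$. The cokernel of the residue map
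$$H^2(X,\mu_{\ell^\infty})\to\bigoplus_{v\notin S}H^1(\cX_{\F_v},\Q_\ell/\Z_\ell)$$
embeds into $H^3(\cX,\mu_{\ell^\infty})$, which is cofinitely generated. By duality $M$ is a finitely generated $\Z_\ell$-module, so $\ell^{r+a}M$ is open in $M$.

It follows that any $\zeta\in\A(X)^{\Br}$ close to $0$ can be written $\ell^{r+a}(\zeta'+u)$, where $\zeta'\in\A(X)^{\Br}$, the element $u$ is supported on $S$, and each $u_v$ has torsion image in $M_v$. Then $\ell^au\in\A(X)^{\Br}$, which proves the openness.

We finish with an iteration used by Balestrieri \cite[Prop.~4.4]{Ba}. Let $\zeta_1$ lie in the closure of $\G(X)$. By the openness and the hypothesis, we can write successively $\zeta_j=z_j+(j+1)\zeta_{j+1}$, with $z_j\in\CH_0(X)$ and $\zeta_{j+1}\in e\A(X)^{\Br}$. Then $\zeta_1$ is the image of $\sum_jj!\,z_j$.
\end{proof}

The next statement is a variant of Harari's formal lemma \cite{Ha}; compare \cite[\S3]{HW}.

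\begin{lem}\label{formal}
Let $X'$ be a dense open subset of a nice variety $X$, and let $\Gamma\subset\Br X'$ be a finite subgroup. If $S$ is large enough, every character of $\Gamma/(\Gamma\cap\Br X)$ has the form $\sum_{v\in S}\langle\,\cdot\,,z_v\rangle$, for 0-cycles $z_v$ on $X'_v$ which are rationally trivial on $X_v$.
\end{lem}

\begin{proof}
It suffices to detect each $A\in\Gamma\setminus\Br X$ by one such cycle. The class $A$ has a nonzero residue along some divisor. By Hilbert irreducibility, this residue specializes to a character $\chi\neq0$ at a general closed point $m$ of the divisor.

Take a smooth projective curve $C\to X$ that meets $X'$ and is transversal to the divisor at $m$. Choose a place $w$ of $k(m)$, above a place $v$ of $k$, and $t\in k(m)_w^*$ with $(\chi,t)_w\neq0$. Choose a function $g$ on $C_v$ with value $t$ at the point $w$ and value $1$ at the other points outside $X'$. Weil reciprocity gives $\langle A,\dv g\rangle=\pm(\chi,t)_w$.
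\end{proof}

The following lemma takes the place of the Tate conjecture for the fibres.

\begin{lem}\label{divisible}
Let $V$ be a nice variety over a local field $F$ of characteristic $0$, with $H^1(\overline V,\Q_\ell)=0$. The divisible subgroup of $H^2(V,\mu_{\ell^\infty})$ pairs trivially with 0-cycles of degree $0$.
\end{lem}

\begin{proof}
If $F$ is archimedean, the pairing is killed by $2$ and the claim is clear. Let $F$ be $p$-adic and $\dim V\ge1$. The divisible subgroup is the image of $H^2(V,\Q_\ell(1))$. Let $\xi$ lie in the latter group, and let $z$ have degree $0$. Choose a nice curve $C\subset V$ containing $\Supp z$, with Jacobian $J$.

After subtracting a multiple of the hyperplane class, we may assume that $\xi$ vanishes on $\overline C$. It then defines $\xi_C\in H^1(F,V_\ell J)$. Up to sign, $\langle\xi,z\rangle$ is the Tate pairing of $\xi_C$ with the Kummer class of $z\in J(F)$. If $\ell\neq p$, this Kummer class is zero.

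Let $\ell=p$. Up to sign, $\xi_C$ is the boundary of the geometric class of $\xi$ for the exact sequence
$$0\to V_pJ\to H^2_c(\overline V\setminus\overline C,\Q_p(1))\to H^2(\overline V,\Q_p(1)).$$
The middle term is de Rham \cite{Ki}, so $\xi_C\in H^1_g(F,V_pJ)$. This subspace is the Kummer image \cite[Ex.~3.11]{BK}, which is isotropic for the Tate pairing.
\end{proof}

\begin{lem}\label{elementary}
\textup{(i)} Let $\cC\to T$ be a smooth projective family of curves over a variety over a local field $F$ of characteristic $0$, and let $L\in\Pic\cC$. The set of $t\in T(F)$ with $L_t\in n\Pic\cC_t$ is open.

\textup{(ii)} On a nice curve in characteristic $0$, a principal divisor is a sum of principal divisors with multiplicities $\pm1$. If $y$ has large enough degree, it is also a sum of differences of reduced members of $|y|$.
\end{lem}

\begin{proof}
(i) Let $t$ lie in this set. By proper base change, the class of $L$ in $H^2(\,\cdot\,,\mu_n)$ vanishes over an \'etale neighbourhood of $t$ to which $t$ lifts. So $L$ is an $n$-th power there. Finally, \'etale maps are open on $F$-points.

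(ii) A closed point $P$ satisfies $P+R\sim R'$, with $R$ and $R'$ reduced, disjoint, and avoiding any given finite set. Use such relations to replace the points of the divisor one at a time. This gives the first claim. For the second, given $D^+\sim D^-$ reduced, add to both a general member of $|y-D^+|$.
\end{proof}

Over a curve we use the existence theorem of Harpaz and Wittenberg. It makes no assumption on the geometry of the generic fibre.

\begin{thm}[{\cite[Thms.~5.1 and 6.2]{HW}}]\label{HWthm}
Let $h:Y\to C$ be a fibration over a curve, all of whose fibres have a component of multiplicity $1$. Let $C^0\subset C$ be a dense open subset, $\mathsf H\subset C^0$ a Hilbertian subset, and $\Gamma\subset\Br h^{-1}(C^0)$ a finite subgroup. Let $y$ be a divisor on $C$ whose degree is large in terms of these data.

For each place $v$, let $z_v$ be an effective 0-cycle on $Y_v$ such that $h_*z_v$ is a reduced member of $|y|$. Suppose that $(z_v)$ is orthogonal to $(\Gamma+h^*\Br k(C))\cap\Br Y$.

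Then for all $S$ and $n$ there are a point $b\in\mathsf H$ and an adelic point $(x_w)$ of $Y_b$ over $k(b)$, orthogonal to $\Gamma$, with $\sum_{w|v}x_w=z_v$ in $\CH'_0(Y_v)/n$ for $v\in S$.
\end{thm}

\subsubsection*{Complete intersection curves}
Let $P=B\times\P^a$, with its Segre embedding. Let $Z\subset P$ be a finite curvilinear subscheme over a field of characteristic $0$. Consider tuples $s$ of $\dim P-1$ forms vanishing on $Z$, whose degrees are large in terms of the length of $Z$. The subscheme $Z$ imposes independent conditions on such forms.

Let $T_Z$ be the open set of tuples that cut out a smooth curve $C_s$. Let $\cC$ be the universal curve, with projections $p:\cC\to T_Z$ and $q:\cC\to B$. Bertini's theorem and a dimension count give the following.
\begin{itemize}
\item[(C1)] $T_Z$ is nonempty, and the curves $C_s$ are geometrically connected.
\item[(C2)] Away from $Z$, the variety $\cC$ is open in a vector bundle over $P\setminus Z$.
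\item[(C3)] Let $W\subset P\setminus Z$ be closed in $P$, of codimension $\geq2$. A general curve misses $W$. A general tuple vanishing at a given geometric point $x\notin Z$ lies in $T_Z$, and its curve meets $W$ at most in $x$.
\end{itemize}
As $\dim B\geq2$, property (C3) applies to the fibres of $P\to B$. So a general $C_s$ is birational onto its image in $B$. By (C2), a connected \'etale cover of an open subset of $B$ stays connected over $\cC$. Over $k$, it therefore stays connected over $C_s$ for $s$ in a Hilbertian subset.

Hence, for $s$ in a suitable Hilbertian subset, a given Hilbertian subset of $B$ contains the image of a Hilbertian subset of $C_s$, with the same residue fields.

\subsection{Proofs of the main theorems}
Fix a dense open subset $U\subset B$ over which $f$ is smooth with geometrically integral fibres. We may assume that there is a multisection $U'\to X_U$, with $U'\to U$ finite \'etale of some degree $e$. A 0-cycle $w$ on a $U$-scheme then has a lift $\widetilde w$ with $f_*\widetilde w=ew$.

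\subsubsection*{Approximation by one closed point}
Let $Y$ be a smooth variety mapping to $X$. Let $n$ be even, and let $\Gamma\subset(\Br Y)[n]$ be finite. For 0-cycles on $Y_v$, we write $z\approx z'$ if they have the same image in $\CH'_0(X_v)/n$ and the same pairing with $\Gamma$. This relation is preserved by small motions of points and by adding multiples of $n$.

The next lemma is in the spirit of Salberger's device \cite{Sa}, as extended to curves in \cite{CT}.

\begin{lem}\label{effective}
Let $C\to B$ be a nice curve of genus $g$ that meets $U$, and let $Y=X_U\times_BC$. Let $y$ be a divisor on $C$, and $z$ a 0-cycle on $Y_v$ with $f_*z=y$ in $\Pic(C_v)/ne$.

For every divisor $D$ of large degree, there is a nonempty open subset of $|y+neD|(k_v)$ consisting of reduced divisors $f_*z'$ with $z'$ effective and $z'\approx z$. If $f_*z\sim y$, it suffices that $\deg D>\deg z^-+2g$, where $z^-$ is the negative part of $z$.
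\end{lem}

\begin{proof}
After adding some $n\widetilde w$ to $z$, we may assume that $f_*z\sim y$. Choose a reduced divisor $R\sim D-f_*z^-$ lying over $U$. The cycle $z+nez^-+n\widetilde R$ is effective and lies over a member of $|y+neD|$. Write it as a sum of closed points, with residue fields $F_i$, and view it as a $k_v$-point of $\Pi=\prod_i\operatorname{Res}_{F_i/k_v}Y_{F_i}$.

The natural map $\Pi\to\operatorname{Sym}^mC_v$ is flat, and it is smooth over the reduced divisors. The composite $\Pi\to\Pic^m$ is smooth at our point, because no nonzero regular differential vanishes on $R$. So the fibre of this composite is smooth at our point and flat over $|y+neD|$. Hence it has $k_v$-points, arbitrarily close to ours, which lie over reduced divisors. Near these points its map to $|y+neD|(k_v)$ is open.
\end{proof}

\begin{prop}\label{closed}
Let $f$ be any fibration with $\dim B\geq2$, and let $\Gamma\subset(\Br X_U)[n]$ be finite. Let $y$ be a 0-cycle on $B$. For $v\in S$, let $z_v$ be a 0-cycle on $(X_U)_v$ with $f_*z_v=y$ in $\CH'_0(B_v)/ne$.

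Then every Hilbertian subset of $U$ contains a point $b$ with the following property: there are points $x_w\in X_b(k(b)_w)$, for $w$ above $S$, such that $\sum_{w|v}x_w\approx z_v$ for all $v\in S$.
\end{prop}

\begin{proof}
We add to $z_v$ a cycle $n\widetilde w$ if $v$ is finite, and a norm from $\bar k_v$ otherwise. We may thus assume that $f_*z_v$ is rationally equivalent to $y$. The aim is to realize these equivalences, modulo $ne$, on a single nice curve over $k$.

\emph{Step 1: a global family of rational equivalences.}
Write $f_*z_v-y=\pi_*\dv g$. Here $\pi$ maps a smooth projective $k_v$-curve, possibly disconnected, to $B_v$. By Lemma \ref{elementary}(ii) we may assume that $g$ has simple zeros and poles.

These data spread out over a smooth finitely generated $k$-subalgebra of $k_v$, in such a way that the zeros, the poles and the support of $z_v$ become finite \'etale. On a smooth $k$-variety, the $k_v$-points that are algebraic over $k$ are dense. So, after moving $z_v$ slightly, we may assume that everything is defined over a number field contained in $k_v$.

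Regard the curves so obtained as $k$-schemes, and let $\pi:\Theta\to B$ be their disjoint union over $v\in S$. Let $E$ be the polar divisor of the function they carry. Let $V$ be the open subset of the affine space $H^0(\Theta,\cO(E))$ on which the zero scheme $E_t$ of the section $t$ is finite \'etale.

The local curve chosen at $v$ is a union of components of $\Theta_v$. Define $t_v\in V(k_v)$ to be $g$ on these components and $1$ on the others. For $t\in V$, put
$$Y_t=E_t\sqcup E\sqcup\Supp y,\qquad y_t=E_t-E+y.$$
Thus $y_t$ is a cycle on the finite \'etale scheme $Y_t$, which maps to $B$. The cycles $y_{t_v}$ and $z_v$ have \emph{equal} images in $B_v$.

Consider triples $(t,\alpha,s)$ of the following kind. The point $t$ lies in $V$. The function $\alpha$ on $Y_t$ embeds it into $B\times\mathbb A^1\subset B\times\P^1$. The tuple $s$ of forms, of a fixed large degree, cuts out a smooth curve through the image. These triples form a smooth $k$-rational variety $T$, since it is obtained from $V$ by taking vector bundles and open subsets. Over $T$ we have a family of nice curves $C_\tau\to B$, with divisors $y_\tau$.

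\emph{Step 2: local points of $T$.}
Fix $v\in S$. Put $Y'=Y_{t_v}\sqcup\Supp z_v$, and let $\Sigma\subset B_v$ be its reduced image. For any function $\alpha$ on $Y'$, let $Z_\alpha\subset\Sigma\times\mathbb A^1$ be defined by the characteristic polynomial of $\alpha$ over $\Sigma$. The $Z_\alpha$ form a flat family of curvilinear schemes, and $\alpha$ defines a map $Y'\to Z_\alpha$.

The pairs $(\alpha,s)$ with $s$ vanishing on $Z_\alpha$ form a vector bundle over the affine space of all $\alpha$. By (C1) there is a pair $(0,s_0)$ whose curve is smooth. For this pair, the map from $Y'$ to the curve factors through $\Sigma$. So the cycle $y_{t_v}-z_v$ maps to the zero divisor.

By Lemma \ref{elementary}(i), the image of $y_{t_v}-z_v$ lies in $ne\Pic C_s$ for all nearby pairs $(\alpha,s)$. Choose such a pair for which $\alpha$ generates the algebra of $Y'$. We obtain a point $\tau_v\in T(k_v)$, and a lift of $z_v$ to $X_U\times_BC_{\tau_v}$, such that $f_*z_v=y_{\tau_v}$ in $\Pic(C_{\tau_v})/ne$.

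\emph{Step 3: conclusion.}
The varieties $X_U\times_BC_\tau$ form a smooth family over $T$. So the lift of $z_v$ extends over an \'etale neighbourhood of $\tau_v$. By Lemma \ref{elementary}(i) again, the congruence persists near $\tau_v$.

Choose $\tau\in T(k)$ close to all the $\tau_v$ and in a suitable Hilbertian subset, and put $C=C_\tau$. The discussion after (C3) applies to this family. Hence the given Hilbertian subset of $U$ contains the image of a Hilbertian subset $\mathsf H$ of $C$, with the same residue fields.

Lemma \ref{effective} gives a very ample linear system on $C$, and a nonempty open subset of it for each $v\in S$. The universal divisor of this system is a projective bundle over $C$. By Hilbert irreducibility, some member lying in all these open subsets is a single closed point of $\mathsf H$. Its image in $B$ is the required point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{split}]
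Let $\zeta\in\A(X)^{\Br}$, let $S\supset S_0$, and let $n$ be even. For $v\in S$, represent $\zeta_v$ modulo $ne$ by a cycle $z_v$ on $(X_U)_v$. The exactness of $\E$ for $B$ provides a cycle $y$ as in Proposition \ref{closed}. We get a point $b$ in the given Hilbertian subset, and points $x_w$ for $w$ above $S$.

Complete the $x_w$ by 0-cycles of degree $1$ at the other places, and apply weak approximation on $X_b$. The resulting cycle is congruent to $\zeta_v$ modulo $n$ for $v\in S$. So $\G(X)$ is dense in $\A(X)^{\Br}$, and Lemma \ref{exact} concludes.
\end{proof}

\subsubsection*{The Brauer groups of the fibres}
From now on we assume 1.1 and 2. Fix a multiple $n$ of $2e$, and put $\mu=\mu_{n^\infty}$. The group $H^0(U,R^2f_*\mu)$ is cofinitely generated, so it is the direct sum of a divisible group and a finite group $\Phi$. Replacing $n$ by a power of itself, we assume that $n\Phi=0$.

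\begin{lem}\label{fibre}
For $b$ in a suitable Hilbertian subset of $U$, the following holds. Let $(x_w)$ be a family of local 0-cycles of degree $1$ on $X_b$. Suppose that it is orthogonal to classes of $H^2(X_b)$ lifting all elements of $\Phi$. Then some 0-cycle on $X_b$ is congruent to $x_w$ in $\CH'_0/n$ for all $w$.
\end{lem}

\begin{proof}
For each $\ell\mid n$, the monodromy group of $R^2f_*\mu_{\ell^\infty}$ on $U$ is a compact $\ell$-adic Lie group, so its Frattini subgroup is open. By Serre's argument \cite[\S10.6]{Se}, the Galois group of $k(b)$ surjects onto it for $b$ in a Hilbertian subset. For such $b$, hypothesis 1.1 and the vanishing of $H^3(k(b))$ give
$$H^2(X_b)/H^2(k(b))=H^0(U,R^2f_*\mu).$$

The family $(x_w)$ defines a character $\chi$ of this group which kills $\Phi$. The character $e\chi$ is given by the cycles $ex_w-\widetilde b$, which have degree $0$. By Lemma \ref{divisible}, $e\chi$ kills the divisible subgroup. Hence so does $\chi$, and $\chi=0$.

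The $n$-primary component of $(x_w)$ therefore lies in $\A(X_b)^{\Br}$. We conclude by hypothesis 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{index}]
After shrinking $U$, the generic 0-cycle of degree $1$ extends to a combination $\sigma$ of finite \'etale multisections. It gives retractions $\sigma^*:H^i(X_U)\to H^i(U)$. By the Leray spectral sequence, $\Phi$ lifts to a finite subgroup $\Gamma\subset H^2(X_U)$ killed by $n$ and by $\sigma^*$.

Let $\zeta\in\A(X)^{\Br}$ and let $S$ be large. By Lemma \ref{formal}, we can represent the $\zeta_v$, for $v\in S$, modulo $ne$ by cycles $z_v$ on $(X_U)_v$ such that $\sum_{v\in S}\langle\,\cdot\,,z_v\rangle$ vanishes on $\Gamma$.

Apply Proposition \ref{closed} with the Hilbertian subset of Lemma \ref{fibre}. Complete the points $x_w$ by the cycle $\sigma(b)$ at the places not above $S$. This family is orthogonal to $\Gamma$. Lemma \ref{fibre} gives a global cycle congruent to $\zeta_v$ modulo $n$ for $v\in S$. As $n$ can be taken arbitrarily divisible, Lemma \ref{exact} concludes.
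\end{proof}

\subsubsection*{Relative classes}
We now assume 1.2 as well.

\begin{lem}\label{bigopen}
There is a big open subset $B^0\supset U$, with preimage $X^0$, such that the following hold for every choice of $\mu$ and every $N$ with $\mu_N\subset\mu$.
\begin{enumerate}
\item[(a)] Each fibre over $B^0$ contains a point at which $f$ is smooth.
\item[(b)] For any $Z\to B^0$, one has $H^3(Z,X_Z)=H^0(Z,R^2f_*\mu)$. The $N$-torsion of this group is $H^0(Z,R^2f_*\mu_N)$.
\item[(c)] The group $H^3(B^0,X^0)$ does not change if $B^0$ is replaced by a smaller big open subset.
\end{enumerate}
Moreover $\Delta(f)$ is finite and is killed by the index of the generic fibre.
\end{lem}

\begin{proof}
By 1.2 we can arrange (a). The topological sheaves $R^if_*\Z$ on $B(\mathbb C)$ are constructible. So we can also arrange that $D=B^0\setminus U$ is a smooth divisor on which all the sheaves $R^2f_*\mu_N$ are locally constant.

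Let $R$ be a strict local ring of $B^0$. Then $X_R$ is regular and has a section. By 1.1, a $\mu_N$-torsor on $X_R$ comes generically from the fraction field of $R$. It is trivial along the section, so it is trivial. Thus $R^1f_*\mu_N=0$ on $B^0$. As the fibres are connected, proper base change gives (b).

Put $\cF=R^2f_*\mu_N$ and let $j:U\to B^0$ be the inclusion. A section of $\cF$ is a pair of sections, over $U$ and over $D$, with the same image in $(j_*j^*\cF)|_D$. This last sheaf is locally constant, by Abhyankar's lemma. Sections of a locally constant sheaf on a smooth variety extend uniquely from dense open subsets. This gives (c).

By purity, $H^3(B)$ injects into $H^3$ of any big open subset. So $\Delta(f)$ is a subquotient of $H^0(B^0,R^2f_*\Q/\Z(1))$, whose primary parts are cofinitely generated. A closed point of the generic fibre gives a finite flat multisection over a big open subset, so its degree kills $\Delta(f)$. The last assertion follows.
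\end{proof}

Put $N=ne$ and $W=B\setminus B^0$. By purity there is an exact sequence
$$0\to H^3(B,X^0)\to H^3(B^0,X^0)\to H^4_W(B),$$
in which the last map sends $\lambda$ to the residue of $\partial\lambda\in H^3(B^0)$. In particular the group
$$\Lambda=H^3(B,X^0)[N]$$
is finite. It controls the Brauer groups of the restrictions of $f$ to general curves, in the following sense.

\begin{lem}[Comparison of Brauer groups]\label{compare}
Let $Z\subset U\times\P^a$ be finite and reduced. For $s\in T_Z(k)$ in a Hilbertian subset, the curve $C=C_s$ maps into $B^0$, the variety $X_C$ is nice, and the following holds.

Every class of $\Br X_C$ killed by $N$ modulo $\Br C$ is represented, modulo $\Br C$, by some $A\in H^2(X_C)$ whose image in $H^3(C,X_C)$ is the restriction of an element of $\Lambda$.
\end{lem}

\begin{proof}
The variety $X\times_B\cC$ is smooth, because $q$ is smooth away from $Z$ and $f$ is smooth over $U$. Put $\cF=R^2f_*\mu_N$. Choose a dense open subset $T^0\subset T_Z$ over which the curves map into $B^0$, the varieties $X_{C_s}$ are nice, and $p_*q^*\cF$ is locally constant.

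\emph{Step 1: extension from $C$ to $B^0$.}
For $s$ in a Hilbertian subset of $T^0$, proper base change shows that every section of $\cF$ on $C_s$ extends to $p^{-1}(T^0)$. By (C2), the restriction of $q$ to $p^{-1}(T^0)$ is, away from $Z$, smooth with geometrically irreducible fibres over its image $B^1$. So the section descends to $B^1$.

The open subset $B^1$ is big. Indeed, for any prime divisor of $B$, some curve meets it transversally at a point outside $Z$, and then so does a general curve. By Lemma \ref{bigopen}(c), the section extends to $B^0$. It agrees with the given one on $C_s\setminus Z$, hence on $C_s$, because $\cF$ is locally constant on $U$. So $H^3(B^0,X^0)[N]$ surjects onto $H^3(C,X_C)[N]$.

\emph{Step 2: extension across $W$.}
For $\lambda$ in the finite group $H^3(B^0,X^0)[N]$, let $\chi_\lambda\in H^1(T^0,\Q/\Z)$ be the trace of $q^*\partial\lambda$ along $p$. We shrink the Hilbertian subset so that $\chi_\lambda(s)=0$ implies $\chi_\lambda=0$. We claim that $\chi_\lambda=0$ implies $\lambda\in\Lambda$.

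Let $W_1$ be a component of $W$ of codimension $2$. By (C2) and (C3), $q^{-1}(W_1)$ is irreducible, dominates $W_1$, and maps birationally onto a divisor $T_1\subset T_Z$. Moreover $q^{-1}(W)$ has only one point over the generic point of $T_1$.

The trace is compatible with Gysin maps. So the residue of $\chi_\lambda$ along $T_1$ equals that of $q^*\partial\lambda$ along $q^{-1}(W_1)$. As $q$ is smooth there, the latter is the pull-back of the residue of $\partial\lambda$ in $H^0(k(W_1),\mu(-2))$. If $\chi_\lambda=0$, all these residues vanish, and the claim follows by purity.

\emph{Step 3.}
Take a Brauer class as in the statement. Its prime-to-$n$ part comes from $\Br C$. Lift its $n$-primary part to $A\in H^2(X_C)$. The kernel of $H^2(X_C)\to\Br X_C$ is divisible, so we may choose $A$ such that $NA$ comes from $H^2(C)$.

By Step 1, the image of $A$ in $H^3(C,X_C)$ is the restriction of some $\lambda$. Then $\partial\lambda$ vanishes on $C$, so $\chi_\lambda(s)=0$. By Step 2, $\lambda\in\Lambda$.
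\end{proof}

\subsubsection*{An invariant of global points}
Let $\Lambda_0$ be the kernel of $\partial:\Lambda\to H^3(B)$. For each $\lambda\in\Lambda_0$, choose a lift $A_\lambda\in H^2(X^0)$. Let $\Gamma\subset\Br X_U$ be the finite subgroup generated by these classes.

Take $S$ large, containing the places above $n$ and $\infty$. We then have a smooth projective model $\cB$ over $\cO_S$, an open subset $\cU\subset\cB$ which extends $U$ and is dense in each fibre, and a smooth proper model $\cX_\cU\to\cU$. We may assume the following.
\begin{itemize}
\item[-] $\cX_\cU\to\cU$ is surjective on points with values in finite fields (Lang--Weil).
\item[-] The restriction $\Lambda\to H^3(B,X_U)$ lifts to a homomorphism $\Lambda\to H^3(\cB,\cX_\cU)$. It sends each $\lambda\in\Lambda_0$ to the image of an extension of $A_\lambda$ to $\cX_\cU$.
\item[-] Lemma \ref{formal} holds for $\Gamma$, and $\Gamma\cap\Br X$ pairs trivially with local 0-cycles outside $S$.
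\end{itemize}

Fix an injective resolution $I^\bullet$ of $\mu$ on the big \'etale site. An element $\lambda\in\Lambda$ is then represented by a pair
$$\beta\in I^3(\cB),\quad a\in I^2(\cX_\cU),\qquad\text{with } d\beta=0 \text{ and } da=f^*\beta.$$

A \emph{marked point} consists of a finite extension $K/k$, a point $b\in U(K)$, and points $x_w\in X_b(K_w)$ for the places $w$ above $S$. Let $\cP$ be the free abelian group on the marked points. The cycles $\sum_{w|v}x_w$ define a homomorphism
$$\rho:\cP\to\prod_{v\in S}\CH'_0(X_v)/n.$$

The point $b$ extends to an $\cO_{K,S}$-point of $\cB$. Since $H^3(\cO_{K,S})=0$, we can write $b^*\beta=dc_b$ with $c_b\in I^2(\cO_{K,S})$. We define $\theta:\cP\to\Hom(\Lambda,\Q/\Z)$ by
$$\theta(K,b,(x_w))(\lambda)=\sum_{w|S}\inv_w\bigl(a(x_w)-c_b\bigr).$$
By global reciprocity this is independent of $c_b$. It then depends only on the class of $(\beta,a)$. For $\lambda\in\Lambda_0$, it equals $\sum_{w|S}\langle A_\lambda,x_w\rangle$.

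We will compute $\theta$ on curves. Let $C\to B$ be a nice curve that meets $U$, and suppose that $\beta|_C=dc$ with $c\in I^2(C)$. Then $A=a-c$ is a class of $H^2(X_U\times_BC)$.

Let $v\notin S$, let $F/k_v$ be finite, and let $x\in C(F)$. The image of $x$ extends to an $\cO_F$-point of $\cB$. On this point $\beta=dc_x$, where $c_x\in I^2(\cO_F)$ is unique up to a coboundary, because $H^2(\cO_F)=H^3(\cO_F)=0$. Put
$$\iota_v(x)=\inv_F\bigl(c_x-c(x)\bigr),$$
and extend $\iota_v$ linearly to divisors on $C_v$. It has the following properties.
\begin{itemize}
\item[(I1)] $\iota_v=0$ for almost all $v$, since $c$ spreads out.
\item[(I2)] $\iota_v$ is locally constant on $C(F)$. Indeed $\beta=dc'$ on an \'etale neighbourhood of the reduction of $x$ with the same residue field. Near $x$, the function $\iota_v$ is the evaluation of the class $c'-c$.
\item[(I3)] If the points of a 0-cycle $z$ on $X_U\times_BC_v$ extend to integral points of $\cX_\cU$, then $\langle A,z\rangle=\iota_v(f_*z)$. Indeed we may take the value of $a$ as $c_x$.
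\item[(I4)] If $C_v$ has a smooth projective model $\cC_v$ mapping to $\cB$, then $\iota_v$ factors through $\Pic C_v$.
\end{itemize}
To see (I4), note that the residue map from $H^2(C_v)$ to $H^1$ of the special fibre is surjective, by cup product with a uniformizer. So $H^3(\cC_v)$ injects into $H^3(C_v)$. Thus $\beta=dc'$ on $\cC_v$, and $\iota_v=\langle c'-c,\,\cdot\,\rangle$.

Suppose that the marked points of $\mathbf y\in\cP$ are lifted to $C$. They give a divisor $y$ on $C$, and cycles $z_v$ above $y$ for $v\in S$. Reciprocity for the classes $c(b)-c_b\in H^2(K)$ yields
\begin{equation}\label{formula}
\theta(\mathbf y)(\lambda)=\sum_{v\in S}\langle A,z_v\rangle+\sum_{v\notin S}\iota_v(y).
\end{equation}

\begin{prop}\label{lift}
If $\mathbf y\in\cP$ and $\theta(\mathbf y)=0$, then $\rho(\mathbf y)$ is the image of a 0-cycle on $X$.
\end{prop}

\begin{proof}
\emph{Step 1: choice of a curve.}
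Let $K_j$ be the fields of the marked points of $\mathbf y$. Using generators of the rings $\cO_{K_j,S}$, embed $\mathcal Z=\coprod_j\Spec\cO_{K_j,S}$ into some $\cB\times\P^a$, over $\cB$. Let $Z$ be its generic fibre. Let $S'$ be the finite set of places $v\notin S$ at which $\mathcal Z$ does not lie over $\cU$.

For $v\in S'$, the scheme $\mathcal Z_{\F_v}$ is curvilinear. Apply repeatedly Poonen's Bertini theorem with Taylor conditions \cite[Thm.~1.2]{Po}. It gives forms over $\F_v$ cutting out a smooth curve which contains $\mathcal Z_{\F_v}$ and a point over $\cU$. Their degrees can be taken arbitrarily large and independent of $v\in S'$. In large degree these forms lift to forms over $\cO_v$ vanishing on $\mathcal Z$.

By weak approximation we find a curve $C=C_s$ as in Lemma \ref{compare}, with two further properties. For $v\in S'$, it has a smooth model $\cC_v\to\cB$ whose special fibre meets $\cU$. It also has a Hilbertian subset $\mathsf H$ which maps into that of Lemma \ref{fibre}, with the same residue fields.

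\emph{Step 2: a family of local cycles.}
The element $\mathbf y$ gives a divisor $y$ on $C$, and cycles $z_v$ on $(X_C)_v$ for $v\in S$. For $v\notin S\cup S'$, put $y_v=y$. For $v\in S'$, the complement in $\cC_v$ of the preimage of $\cU$ is finite over $\cO_v$. So there is a divisor $y_v\sim y$ whose closure avoids it.

For all $v\notin S$, Hensel's lemma lifts $y_v$, point by point, to a cycle $z_v$ which is integral on $\cX_\cU$. Thus $f_*z_v\sim y$ at every place, and $(z_v)$ is orthogonal to $\Br C$.

Let $A$ and $\lambda$ be as in Lemma \ref{compare}. Over $U$ we have $A=a-c$, for some $c\in I^2(C)$ with $dc=\beta|_C$. By (I3), (I4) and \eqref{formula},
$$\sum_v\langle A,z_v\rangle=\theta(\mathbf y)(\lambda)=0.$$
Hence $(z_v)$ is orthogonal to every class of $\Br X_C$ killed by $N$ modulo $\Br C$. By Lemma \ref{compare}, there are finitely many such classes modulo $\Br C$.

\emph{Step 3: passage to a fibre.}
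Since $H^3(k(C))=0$, there is a finite subgroup $\Gamma_C\subset H^2(X_{k(C)})$ that maps onto $\Phi$. Let $A$ lie in $(\Gamma_C+f^*\Br k(C))\cap\Br X_C$. Then $nA=f^*\alpha$ for some $\alpha\in\Br k(C)$. Restricting to the normalized closure of the multisection and corestricting, we get $e\alpha\in\Br C$. So $A$ is killed by $N$ modulo $\Br C$, and $(z_v)$ is orthogonal to $A$.

The degrees of the cycles $z_v^-$ are bounded. So we may apply Lemma \ref{effective} at all places with one divisor $D$. We do this with a multiple of $n$ that kills representatives of the finitely many classes of Step 2, and we preserve the values of these representatives. The new family satisfies the hypotheses of Theorem \ref{HWthm}.

We obtain $b\in\mathsf H$ and an adelic point of $X_b$ which is orthogonal to $\Gamma_C$ and induces $\rho(\mathbf y)$. Lemma \ref{fibre} finishes the proof.
\end{proof}

It remains to see how far $\theta$ can be changed without changing $\rho$.

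\begin{prop}\label{test}
If $\lambda\in\Lambda$ is annihilated by $\theta(\ker\rho)$, then $\partial\lambda\in\Delta(f)$.
\end{prop}

\begin{proof}
The class $\partial\lambda$ vanishes on $X^0$, so we must show that it lies in $\V(B)$. Let $u\notin S$, and let $E\subset\cB_{\F_u}$ be an integral curve. We show that $\beta$ vanishes on the normalization of $E$.

\emph{Step 1: a test curve.}
Choose $\dim B-1$ general forms over $k$, of a large degree divisible by $N$, subject to two conditions. Their reductions at $u$ generate the maximal ideal of the local ring of $\cB_{\F_u}$ at $E$. The first form is positive definite at each real place. They cut out a nice curve $C\subset B$ which meets $U$ and has no real points.

The closure of $C_u$ in $\cB_{\cO_u}$ contains $E$ and is regular at its generic point. By resolution of singularities, $C_u$ has a regular proper model $\cC_u\to\cB$ to which the normalization of $E$ maps. It suffices to show that $\beta$ vanishes on $\cC_u$.

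We first check that $\beta$ vanishes on $C$. Its trace in $H^1(k,\Q/\Z)$ is zero, because $N$ kills the class of $\beta$ and divides the cycle class of $C$. Let $J$ be the Jacobian of $C$. Over $k$ and over its real completions, the Hochschild--Serre spectral sequence embeds the kernel of the trace into $H^2(\,\cdot\,,J)$. Here we use that $H^3$ of these fields vanishes, and that $H^2(C)$ surjects onto $H^2(C_{\bar k})$.

The group $H^2(k,J)$ is detected at the real places \cite[I.6.26]{Mi}. At these places $H^3(C_v)=0$, since $C$ has no real points. So $\beta|_C=dc$ for some $c$, and we have $A$ and the functions $\iota_v$ as above.

\emph{Step 2: $\iota_u$ factors through $\Pic C_u$.}
Apply Lemma \ref{effective} with $y=0$ and $z=0$, with the class $A$, and with a multiple of $n$ that kills $A$. We get linear systems $|y'|$ of arbitrarily large degree, with a nonempty open subset $\Omega_v$ for each $v\in S$. The members of $\Omega_v$ lift to effective cycles which are trivial modulo $n$ and orthogonal to $A$.

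By (I1), only finitely many $v\notin S\cup\{u\}$ have $\iota_v\neq0$. For each of them, (I2) gives a nonempty open set $\Omega_v$ of reduced divisors on which $\iota_v$ is constant.

Let $D_1$ and $D_2$ be reduced members of $|y'|(k_u)$. Choose global members $y_1$ and $y_2$ that lie in all the $\Omega_v$ and are close at $u$ to $D_1$ and $D_2$ respectively. Each $y_i$ underlies an element of $\ker\rho$. By \eqref{formula} and the hypothesis, $\sum_{v\notin S}\iota_v(y_i)=0$. Subtracting these two equalities gives $\iota_u(D_1)=\iota_u(D_2)$. The claim follows from Lemma \ref{elementary}(ii).

\emph{Step 3: $\beta$ vanishes on $\cC_u$.}
We follow an argument of Colliot-Th\'el\`ene and Saito \cite{CTS}. The pair $(\beta,c)$ defines a class $\gamma\in H^3(\cC_u,C_u)$, that is, a class with support in the special fibre. Up to sign, $\iota_u(x)$ is its pull-back to $H^3(\cO_F,F)=H^2(F)$. So $\iota_u$ is a character of $\Pic C_u$ killed by a power of $n$.

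By Lichtenbaum's duality \cite{Li}, this character is given by a class of $H^2(C_u)$. Adding that class to $c$ over $k_u$, we may assume that $\iota_u=0$.

By purity, $\gamma$ is determined by its residues along the components of the special fibre. These are characters of the fundamental groups of the components of the smooth locus of the reduced special fibre. Through each closed point of this locus passes a regular horizontal divisor, transversal to the component. The value of $\iota_u$ on its generic point is, up to sign, the value of the residue on the Frobenius of the closed point.

By Chebotarev's theorem all the residues vanish. So $\gamma=0$, and its image $\beta\in H^3(\cC_u)$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The assertions on $\Delta(f)$ were proved in Lemma \ref{bigopen}. Let $\cP_1\subset\cP$ consist of the $\mathbf y$ such that $\theta(\mathbf y)$ vanishes on $\Lambda_0$.

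We claim that $\rho(\cP_1)$ contains the image of $\A(X)^{\Br}$. Let $\zeta\in\A(X)^{\Br}$, and let $n'$ be a power of $n$ that kills $\Gamma$. By Lemma \ref{formal}, we can represent the $\zeta_v$, for $v\in S$, modulo $n'e$ by cycles $z_v$ on $(X_U)_v$ such that $\sum_{v\in S}\langle\,\cdot\,,z_v\rangle$ vanishes on $\Gamma$. By hypothesis 3, Proposition \ref{closed} applies with $n'$ in place of $n$. It gives a marked point which lies in $\cP_1$ and has the same image as $\zeta$. This proves the claim.

Put $\Lambda_1=\partial^{-1}(\Delta(f))\subset\Lambda$. Then $\Lambda_1/\Lambda_0$ is a subgroup of $\Delta(f)$, and $\theta$ induces a map
$$\cP_1\to\Hom(\Lambda_1/\Lambda_0,\Q/\Z).$$
Let $\mathbf y$ lie in its kernel. By Proposition \ref{test}, $\theta(\mathbf y)$ vanishes on the annihilator of $\theta(\ker\rho)$. As $\Lambda$ is finite, $\theta(\mathbf y)=\theta(\mathbf y_0)$ for some $\mathbf y_0\in\ker\rho$. Proposition \ref{lift}, applied to $\mathbf y-\mathbf y_0$, shows that $\rho(\mathbf y)$ comes from a global 0-cycle.

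Let $Q_{S,n}$ be the image of $\A(X)^{\Br}$ in $\prod_{v\in S}\CH'_0(X_v)/n$, modulo the image of $\CH_0(X)$. We have shown that $Q_{S,n}$ is a subquotient of $\Hom(\Delta(f),\Q/\Z)$, for a cofinal set of pairs $(S,n)$.

These groups have bounded order and surjective transition maps, so they stabilize. Their stable value is the quotient of $\A(X)^{\Br}$ by the closure of $\G(X)$. This quotient is finite, so $\G(X)$ is closed by Lemma \ref{exact}. The theorem follows.
\end{proof}

\end{document}
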